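\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{algo}{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\newcommand{\db}{\bar d}
\newcommand{\Data}{\mathcal{D}}
\newcommand{\List}{\mathcal{L}}
\newcommand{\Mass}{\mathcal{M}}
\newcommand{\Settle}{\textsc{Settle}}
\newcommand{\Chk}{\textsc{Check}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{center}
{\LARGE\bf Private Linear Programming by a Sketched Barrier Method:\\[3pt]
Polynomial Time and Almost-Linear Dependence on Dimension}

\vspace{.6cm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study feasible linear programs in $d$ variables in which every constraint is a private record. A differentially private solver has to violate $\Omega(d/\varepsilon)$ constraints. Exponential-time methods match this bound up to logarithmic factors. Among polynomial-time methods with polylogarithmic dependence on the accuracy $\rho$, the best previous bound known to us is quadratic in $d$. We give a polynomial-time $(\varepsilon,\delta)$-private algorithm that satisfies, to accuracy $\rho$, all but $d^{1+o(1)}\log^2(1/\rho)/\varepsilon$ constraints, up to further logarithmic factors. This determines the optimal exponent of the dimension. The algorithm is a barrier method that never reveals its Hessian and publishes only Gaussian sketches with polylogarithmically many rows. Its steps are released by a multi-scale procedure that locates their few large coordinates first. As an application, halfspaces with margin $\rho$ can be learned privately, properly and in polynomial time from a number of examples that is almost linear in $d$ and polylogarithmic in $1/\rho$.
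\end{abstract}

\section{Introduction}

Many linear programs are assembled from personal data, with one constraint per individual. The basic example is the search for a halfspace consistent with a labeled sample. A differentially private algorithm~\cite{DMNS} cannot satisfy every constraint of such a program~\cite{HRRU}, so its quality is measured by the number that it violates. For $d$ variables and privacy parameter $\varepsilon$, this number is at least of order $d/\varepsilon$. The exponential mechanism~\cite{MT,KLNRS}, run over a net of resolution $\rho$, violates $O(d\log(1/\rho)/\varepsilon)$ constraints by more than $\rho$, but its running time is exponential in $d$. Other inefficient methods improve the dependence on the resolution at the price of a larger power of $d$~\cite{BMNS,KMST20}.

Efficient algorithms have been much further from the lower bound. Private first-order methods~\cite{BST,NUZ} have guarantees that are polynomial in $1/\rho$, and so degrade on ill-conditioned instances. Kaplan, Mansour, Moran, Stemmer and Tur~\cite{KMMST} obtained a polynomial-time algorithm with polylogarithmic dependence on $1/\rho$ by privatizing a rescaled perceptron. For homogeneous programs with margin $\rho$, their bound scales as $d^5$. Ene, Nguyen, Nguyen and Vladu~\cite{ENNV} reduced it to $\widetilde O(d^2\sqrt{\log(1/\rho)}/\varepsilon)$, which is the best bound that we know of. It has remained open whether an efficient algorithm can attain the linear dependence on $d$. There is a natural obstacle. Rescaling methods publish a preconditioner, and privately estimating a covariance matrix in spectral norm requires on the order of $d^{3/2}$ records~\cite{KMS}.

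In this paper, we show that the exponent one is attainable in polynomial time. Our choice of a barrier method is loosely inspired by the Newton Sketch of Pilanci and Wainwright~\cite{PW}: a barrier method can be driven by a random projection of a square root of its Hessian, and it keeps its affine-invariant guarantees when this is done. They sketch in order to save arithmetic. We sketch in order to limit what is disclosed. Each stage of our method solves a convex program on the confidential data, and publishes a noisy step together with a sketch, having polylogarithmically many rows, of the new inverse Hessian. Such a sketch is far too small to determine the matrix. It does give the local norm of any fixed constraint, which is all that a record needs in order to compute its own weight for the next stage. The number of stages is $O(\log(1/\rho))$.

The main difficulty is that the steps are long. They are bounded only in a weighted $\ell_1$-norm, which does not provide the strong convexity required for private release. We resolve this by a recursive localization procedure. It finds the large coordinates of a step using coarse noise, and then adds curvature around them while almost preserving the gradient. Each such change may create new large coordinates, but we prove that the effect decays geometrically.

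Several ingredients come from earlier work. Gaussian projections are known to be private when leverage scores are small~\cite{BBDS,AKTVZ}. Noise shaped by a covariance that stays secret has been used for mean estimation and least squares~\cite{BHS,KDH,Brown24}. Releasing the minimizer of a strongly convex program with added noise is output perturbation~\cite{CMS}, and repeating it with increasing curvature is the localization of Feldman, Koren and Talwar~\cite{FKT}. Their regularizer is public, whereas ours is built from the records, which is why we need a different scheme. On the optimization side, we draw on inscribed ellipsoids and weighted barriers~\cite{TKE,LS}, on estimating leverage scores by projection~\cite{SS}, on recomputing row weights from a short global description~\cite{LSZZZ,AG}, and on updating only those coordinates that have moved~\cite{CLS}.

Section~\ref{SecBack} states the problem and recalls two facts about Gaussian sketches. Section~\ref{SecAlg} describes the algorithm and states the main theorem. Section~\ref{SecApp} gives the matching lower bound and the application to learning. The proofs are in Section~\ref{SecProofs}, and a few routine arguments are left to the appendices.

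\section{Background}\label{SecBack}

We write $\|x\|_H=(x^THx)^{1/2}$ for a positive definite matrix $H$, and $\|\cdot\|_F$ for the Frobenius norm. Logarithms are natural. Running times refer to real arithmetic with access to standard Gaussian samples.

\subsection{Linear programs with private constraints}

A \emph{record} is a pair $(a_i,b_i)\in\R^d\times\R$ with $\|a_i\|_2\le1$ and $|b_i|\le1$. It represents the constraint $\ip{a_i}{x}\ge b_i$. A data set $\Data$ is a collection of at most $n$ records, where the bound $n$ is public. Two data sets are \emph{neighbors} if one is obtained from the other by adding a record. An algorithm $\mathcal A$ is $(\varepsilon,\delta)$-private if
\[
\mathbb P[\mathcal A(\Data)\in\mathcal S]\le e^\varepsilon\,\mathbb P[\mathcal A(\Data')\in\mathcal S]+\delta
\]
for all neighbors $\Data,\Data'$ and all events $\mathcal S$. Throughout, $\varepsilon\in(0,1]$ and $\delta\in(0,1/2]$.

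We call $\Data$ \emph{feasible} if some $x^*$ with $\|x^*\|_2\le1$ satisfies all of its constraints. Given an accuracy $\rho\in(0,1]$, we say that $x$ \emph{misses} record $i$ if $\ip{a_i}{x}\le b_i-\rho$. The goal is to be private on all data sets, and to miss few records on feasible ones. A homogeneous program with margin $\rho$ is the special case $b_i=\rho$. There, every record that is not missed satisfies $\ip{a_i}{x}>0$.

\subsection{Gaussian sketches}

Let $S$ be a matrix with $m$ rows and i.i.d.\ standard Gaussian entries, and let $M\succ0$. The rows of $SM^{1/2}$ are independent $N(0,M)$ vectors. For a fixed vector $g$ and $s\in(0,1)$, the $\chi^2$ tail bound gives
\begin{equation}\label{EqJL}
\mathbb P\Big[\,\big|\tfrac1m\|SM^{1/2}g\|_2^2-g^TMg\big|>s\,g^TMg\Big]\le2e^{-ms^2/8}.
\end{equation}
We measure what a row discloses by the R\'enyi divergence $D_\alpha(P\|P')=\frac1{\alpha-1}\log\mathbb E_P[(dP/dP')^{\alpha-1}]$, as in~\cite{Mironov}. The following standard estimate is proved in Appendix~\ref{AppGauss}.

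\begin{lemma}\label{LemGauss}
Suppose that $\|\Sigma^{-1/2}(w-w')\|_2\le\beta$ and $\|\Sigma^{-1/2}\Sigma'\Sigma^{-1/2}-I\|_F\le\beta$. If $\alpha\ge2$ and $\alpha\beta\le1/2$, then $D_\alpha\big(N(w,\Sigma)\,\|\,N(w',\Sigma')\big)\le2\alpha\beta^2$.
\end{lemma}

\section{The sketched barrier method}\label{SecAlg}

Set $\db=d+1$. For $y=(x,\tau)\in\R^{\db}$, define the relaxed slacks
\[
s_i(y)=\ip{a_i}{x}-b_i+\tau .
\]
They are all positive at $y^0=(0,2)$. The algorithm drives $\tau$ below $\rho$ while keeping most of them positive. Its numerical parameters are collected in Section~\ref{SecMain}.

\subsection{The barrier step}

At stage $t$, the algorithm holds a public point $y^t=(x^t,\tau^t)$ with $\tau^t>0$, and a set of \emph{active} records, each with $s_i(y^t)>0$. We normalize the active constraints and the last coordinate by setting
\[
g_i=\frac{(a_i,1)}{s_i(y^t)},\qquad g_0=\frac{e_{\db}}{\tau^t},
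\]
so that $s_i(y^t+\Delta)=s_i(y^t)(1+\ip{g_i}{\Delta})$. The algorithm also holds a list $\List$ of pairs $(v_r,z_r)\in(0,\infty)\times\R^{\db}$. Each pair is either public or \emph{owned} by one record. The list defines a Hessian and a weighted $\ell_1$-norm,
\[
H=\sum_rv_rz_rz_r^T,\qquad \|\Delta\|_{\List}=\sum_rv_r|\ip{z_r}{\Delta}| .
\]
Neither of them is ever published.

A stage chooses a step $\Delta$ and a matrix $M\succ0$. Define the affine functions
\[
u_i(\Delta,M)=g_i^TMg_i-2\ip{g_i}{\Delta}-1 .
\]
If $u_i\le0$, then the ellipsoid with center $y^t+\Delta$ and shape matrix $M$ lies in the halfspace $s_i\ge0$. We enforce these inequalities softly, using the nonnegative convex function
\[
f(u)=\int_{-\infty}^u\min\{1,e^{p(s+1/2)}\}\,ds .
\]
The objective of the stage is the jointly convex function
\begin{equation}\label{EqF}
F(\Delta,M)=-\log\det M+\tfrac14\tr(HM)+\frac1K\sum_{i\text{ active}}f(u_i)
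+256\,\db\,\big|\ip{g_0}{\Delta}+\tfrac1{16}\big|+\lambda\|\Delta\|_{\List}.
\end{equation}
The fourth term asks for $\tau$ to decrease by a sixteenth, and the factor $1/K$ limits the influence of any one record. Optimality in $M$ reads
\begin{equation}\label{EqStat}
M^{-1}=\tfrac14H+\sum_{i\text{ active}}\mu_i\,g_ig_i^T,\qquad\text{where }\mu_i=f'(u_i)/K .
\end{equation}
Thus $M^{-1}$ is the Hessian of a weighted logarithmic barrier plus a discounted copy of $H$. A sketch of $M^{1/2}$ and a noisy copy of $\Delta$ suffice for record $i$ to estimate $u_i$, and hence its weight $\mu_i$.

\subsection{Releasing a long step}

The following example, which is meant only as intuition, shows why $\Delta$ cannot be released directly.

\begin{example}[One long coordinate]
Let $\List$ consist of $K$ copies of $(1/K,e_j)$ for each $j$, so that $H=I$ and $\|\cdot\|_{\List}$ is the $\ell_1$-norm. The steps that we must allow have norm of order $d$, and one of them is $d\,e_1$. A quadratic regularizer that charges only $O(d)$ for this step has curvature of order $1/d$. A single record may then move the minimizer by $d/K$. Noise of this size is harmless only if $K$ is of order $d$, which would lead to $d^2$ missed records. However, only a few coordinates can be long, and coarse noise is enough to locate them.
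\end{example}

We therefore regularize at several scales $\omega_j=\Lambda^j$, for $j=0,\dots,J$. Let $h$ be the Huber function, given by $h(s)=s^2/2$ for $|s|\le1$ and $h(s)=|s|-1/2$ otherwise. Each pair $r$ has a center $c_{rj}$ and an offset $\phi_{rj}$ at each scale, all of which are zero at the start of a stage. They define
\begin{equation}\label{EqPsi}
\Psi(\Delta)=\theta\sum_rv_r\sum_{j=0}^J\Big\{\omega_j\,h\Big(\frac{\ip{z_r}{\Delta}-c_{rj}}{\omega_j}\Big)+\phi_{rj}\ip{z_r}{\Delta}\Big\}.
\end{equation}
The \emph{current minimizer} is the minimizer $(\Delta,M)$ of $F+\Psi$, with ties broken by a fixed rule. We say that \emph{scale $j$ is localized} if the current minimizer satisfies
\[
|\ip{z_r}{\Delta}-c_{rj}|\le\omega_j/2\qquad\text{for all }r .
\]
In that case $\Psi$ has curvature at least $\theta H/\omega_j$ near $\Delta$. This permits a release that is accurate enough to work on scale $j-1$.

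\begin{algo}[Localization]\label{AlgLoc}
The procedure $\Chk(j)$, when it is the $k$th check of the stage, acts as follows.
\begin{enumerate}
\item Compute the current minimizer. Release $\widetilde\Delta=\Delta+\nu\omega_jH^{-1/2}\xi$, with a fresh $\xi\sim N(0,I)$.
\item Let $\gamma_k=(1+k/T)/8$. For each $r$ with $|\ip{z_r}{\widetilde\Delta}-c_{rj}|>\gamma_k\omega_j$, \emph{re-center} the pair: first add $h'\big((\ip{z_r}{\widetilde\Delta}-c_{rj})/\omega_j\big)$ to $\phi_{rj}$, and then set $c_{rj}=\ip{z_r}{\widetilde\Delta}$.
\end{enumerate}
The procedure $\Settle(J)$ does nothing. For $j<J$, the procedure $\Settle(j)$ repeats the following $Q$ times: run $\Settle(j+1)$, and then run $\Chk(j)$.
\end{algo}

The offset is chosen so that re-centering leaves the gradient of $\Psi$ at $\widetilde\Delta$ unchanged. A call of $\Settle(0)$ makes $T=Q+Q^2+\dots+Q^J$ checks.

\subsection{The full algorithm and its guarantee}\label{SecMain}

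The parameters that depend only on the dimension are
\begin{equation}\label{EqPar1}
\begin{gathered}
J=\Big\lceil\sqrt{\tfrac{\log(d+15)}{\log\log(d+15)}}\,\Big\rceil,\qquad Q=3J+1,\qquad T=\sum_{j=1}^JQ^j,\\
\lambda=2^{-8},\qquad\theta=\frac{\lambda}{4T},\qquad\Lambda=(2^{20}\db\,T^3)^{1/J}.
\end{gathered}
\end{equation}
The remaining ones are
\begin{equation}\label{EqPar2}
\begin{gathered}
N=\lceil32\log(2/\rho)\rceil,\qquad\ell=\log(2n\db NT/\delta),\qquad p=4\ell,\qquad m=\lceil2^{20}\ell^3\rceil,\\
\kappa=\frac1{32p\sqrt{\Lambda T^5N}},\quad\nu=\frac{\kappa}{8\sqrt\ell},\quad R=N(T+1+m),\quad\beta=\frac{\varepsilon}{8\ell\sqrt R},\quad K=\frac{160\Lambda}{\theta\nu\beta}.
\end{gathered}
\end{equation}
We have made no effort to optimize the constants.

\begin{algo}[Private sketched barrier method]\label{AlgMain}
Start from $y^0=(0,2)$, with all records active and with the public pairs $(1,\sqrt2\,e_j)$, $j=1,\dots,\db$, in $\List$. For $t=0,\dots,N-1$:
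\begin{enumerate}
\item Append the public pair $(1,g_0)$ to $\List$. Set all centers and offsets to zero, and run $\Settle(0)$.
\item Compute the current minimizer $(\Delta,M)$. Release $\widetilde\Delta=\Delta+\nu H^{-1/2}\xi$ and $B=SM^{1/2}$, where $\xi\in\R^{\db}$ and $S\in\R^{m\times\db}$ are fresh standard Gaussians.
\item Set $y^{t+1}=y^t+\widetilde\Delta$. If $\tau^{t+1}/\tau^t\notin[1/2,1]$, stop and output $0$.
\item Replace every pair $(v_r,z_r)$ by $(v_r,z_r/2)$. For each active record $i$, compute
\[
\widehat u_i=\tfrac1m\|Bg_i\|_2^2-2\ip{g_i}{\widetilde\Delta}-1,\qquad\widehat\mu_i=f'(\widehat u_i)/K,
\]
and append the pair $(8\widehat\mu_i,\,g_i/2)$, owned by $i$. If the weights of the pairs owned by $i$ now sum to at least $8/K$, declare $i$ inactive. Its pairs remain in $\List$.
\end{enumerate}
Output $x^N$.
\end{algo}

A record that stays active has $f'(\widehat u_i)<1$. Hence $\widehat u_i<-1/2$ and $1+\ip{g_i}{\widetilde\Delta}>3/4$, so its slack stays positive. Let $L=\log(4/\rho)$, and define
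\[
\chi(d)=\exp\Big(c\sqrt{\log(d+15)\,\log\log(d+15)}\Big)=d^{o(1)},
\]
where $c$ is a sufficiently large universal constant.

\begin{theorem}[Private linear programming]\label{ThmMain}
Algorithm~\ref{AlgMain} has the following properties.
\begin{enumerate}
\item[(a)] It is $(\varepsilon,\delta)$-private.
\item[(b)] If $\Data$ is feasible, then with probability at least $1-\delta$ the output misses at most
\begin{equation}\label{EqBound}
112\,\db\,KN\;\le\;\frac{d\,\chi(d)}{\varepsilon}\;L^2\,\log^4\!\Big(\frac{2nL}{\delta}\Big)
\end{equation}
records.
\item[(c)] It can be implemented, with the same guarantees, in time polynomial in $n$, $d$, $L$, $\log(1/\varepsilon)$ and $\log(1/\delta)$.
\end{enumerate}
\end{theorem}

The bound involves no condition number other than $L$, and it depends only polylogarithmically on the number of constraints. Up to logarithmic factors, it improves on the bound $d^2\sqrt L/\varepsilon$ of~\cite{ENNV} whenever $L\le d^{2/3-c'}$ for a constant $c'>0$. The improvement is a factor $d^{1-o(1)}$ when $L=d^{o(1)}$, which includes every inverse-polynomial or inverse-quasi-polynomial margin. When $L$ is larger than about $d^{2/3}$, the earlier bound is the better one.

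\section{Optimality and an application to learning}\label{SecApp}

\subsection{The exponent of the dimension}

The following lower bound is folklore. We prove it in Appendix~\ref{AppLower} for completeness.

\begin{proposition}\label{PropLower}
Let $\rho\le d^{-1/2}$, $\delta\le\varepsilon/100$ and $n\ge d/\varepsilon$. Suppose that an $(\varepsilon,\delta)$-private algorithm misses at most $k$ records with probability at least $0.99$ on every feasible data set. Then $k\ge d/(50\varepsilon)$.
\end{proposition}

In this range, and when $L$ and $\log(n/\delta)$ are $d^{o(1)}$, the optimal number of missed records is therefore $d^{1+o(1)}/\varepsilon$. This holds with or without the restriction to polynomial time.

\subsection{Learning halfspaces}

Consider a distribution over examples $(a,\sigma)$ with $\|a\|_2\le1$ and $\sigma\in\{-1,1\}$. Suppose that some unit vector $x^*$ satisfies $\sigma\ip{a}{x^*}\ge\rho$ almost surely. The error of a vector $x$ is $\mathbb P[\sigma\ip{a}{x}\le0]$.

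\begin{corollary}\label{CorLearn}
For every $\eta\in(0,1)$, there is a polynomial-time $(\varepsilon,\delta)$-private algorithm that, with probability at least $1-2\delta$, returns a vector with error at most $\eta$. Its sample size is
\[
\frac{d^{1+o(1)}}{\eta\,\varepsilon}\;L^2\,\log^4\!\Big(\frac{2L}{\eta\varepsilon\delta}\Big).
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{ThmMain} to the records $(\sigma_ia_i,\rho)$. The output has empirical error at most $k/n$, where $k$ is the bound~\eqref{EqBound}. By the relative deviation inequality for VC classes~\cite[Section~5.1]{BBL}, with probability at least $1-\delta$ the error of every vector is at most twice its empirical error plus $O\big((d\log(2n)+\log(1/\delta))/n\big)$. The stated sample size makes both terms at most $\eta/2$.
\end{proof}

\section{Proofs}\label{SecProofs}

We first reduce Theorem~\ref{ThmMain} to four lemmas, and then prove the lemmas in turn.

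\subsection{Proof of Theorem~\ref{ThmMain}}

The \emph{transcript} is the sequence of all released vectors, with the rows of each $B$ counted separately. It has at most $R$ entries, and it determines the output. We record three facts that hold on every run.

First, the state of a record consists of its activity, its vector $g_i$, and its pairs with their centers and offsets. This state is a function of that record and the transcript alone. It is therefore defined even for a record that is absent from the data set.

Second, the weights owned by a record sum to at most
\[
V:=\frac{16}K=\frac{\beta\theta\nu}{10\Lambda}\le\frac{\theta}{20}.
\]

Third, a check changes at most one offset of each pair, and by at most one. Since $J+1\le T$, the summand of~\eqref{EqPsi} indexed by $r$ has slope at most $\theta v_r(J+1+T)\le\lambda v_r/2$ as a function of $\ip{z_r}{\Delta}$. Hence
\begin{equation}\label{EqLip}
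|\Psi(\Delta)-\Psi(\Delta')|\le\tfrac\lambda2\|\Delta-\Delta'\|_{\List}.
\end{equation}
In particular, $F+\Psi$ is coercive and has a minimizer, which satisfies~\eqref{EqStat}.

Now fix a data set $\Data$ and a neighbor $\Data'$. Unprimed quantities refer to $\Data$, and primed ones to $\Data'$ with the same transcript. In a given stage, call a vector \emph{relevant} if it is a public $z_r$, or if it is a $z_r$ or an active $g_i$ belonging to a record of $\Data\cup\Data'$. We call a transcript, or a prefix of one, \emph{good} if each release $\widetilde\Delta$ with noise level $\nu\omega$ and each completed sketch $B$ satisfy
\begin{equation}\label{EqGood}
|\ip{g}{\widetilde\Delta-\Delta}|\le\kappa\,\omega\,\|g\|_{H^{-1}}
\qquad\text{and}\qquad
\big|\tfrac1m\|Bg\|_2^2-g^TMg\big|\le\frac{g^TMg}{16p}
\end{equation}
for all relevant $g$.

The relevant vectors are fixed before the noise is drawn. By the Gaussian tail bound and~\eqref{EqJL}, each inequality holds, even with half the stated tolerance, except with probability $2e^{-8\ell}$. There are at most $9n\db N^2T$ inequalities. Hence, when the algorithm is run on $\Data$,
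\begin{equation}\label{EqGoodProb}
\mathbb P[\text{the transcript is good}]\ge1-\delta/2 .
\end{equation}

Each of the next three lemmas concerns an arbitrary moment of the run at which the transcript so far is good. None of them assumes feasibility.

\begin{lemma}[Normalization]\label{LemNorm}
Every relevant vector satisfies $\|g\|_{H^{-1}}\le1$. Moreover, in Step~4 of Algorithm~\ref{AlgMain}, every active record of $\Data$ satisfies $\mu_i/2\le\widehat\mu_i\le2\mu_i$.
\end{lemma}

\begin{lemma}[Localization]\label{LemLoc}
Scale $J$ is always localized, and in fact $\|\Delta\|_H\le\omega_J/2$. For every $j$, scale $j$ is localized whenever a call of $\Settle(j)$ has just ended.
\end{lemma}

\begin{lemma}[Sensitivity]\label{LemSens}
If scale $j$ is localized, then $\|\Delta-\Delta'\|_H\le5V\omega_j/\theta$. If scale $0$ is localized, then also $\|M^{-1/2}M'M^{-1/2}-I\|_F\le8V/\theta$.
\end{lemma}

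\begin{lemma}[Progress]\label{LemProg}
Suppose that $\Data$ is feasible and the transcript is good. Then in every stage $29/32\le\tau^{t+1}/\tau^t\le31/32$, and the pairs appended in Step~4 have total weight at most $896\,\db$.
\end{lemma}

\paragraph{Privacy.}
Consider a release that follows a good prefix. We claim that its laws under $\Data$ and $\Data'$ satisfy the hypotheses of Lemma~\ref{LemGauss}, with $\beta$ as in~\eqref{EqPar2}. Note that $\beta=10V\Lambda/(\theta\nu)$.

A call of $\Chk(j)$ immediately follows a call of $\Settle(j+1)$. By Lemmas~\ref{LemLoc} and~\ref{LemSens}, the standardized difference of the means is at most
\[
\frac{5V\omega_{j+1}}{\theta\,\nu\omega_j}=\frac\beta2 .
\]
By Lemma~\ref{LemNorm}, we have $H^{-1/2}H'H^{-1/2}=I\pm G$ with $G\succeq0$ and $\tr G\le V$. The standardized difference of the covariances is therefore at most $2V\le\beta$. The releases in Step~2 of Algorithm~\ref{AlgMain} follow $\Settle(0)$. The same bounds then apply to $\widetilde\Delta$, and the second part of Lemma~\ref{LemSens} covers each row of $B$. This proves the claim.

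Let $P$ and $P'$ be the laws of the transcript under the two data sets, and set $\alpha=1+2\ell/\varepsilon$. Then $\alpha\ge2$, $\alpha\beta\le1/2$ and $2\alpha\beta^2R\le\varepsilon/2$. Conditioning on one release at a time and using Lemma~\ref{LemGauss}, we get
\[
\mathbb E_P\Big[\mathbf 1\{\text{good}\}\Big(\frac{dP}{dP'}\Big)^{\alpha-1}\Big]\le e^{(\alpha-1)\,2\alpha\beta^2R}\le e^{(\alpha-1)\varepsilon/2}.
\]
By Markov's inequality, the event that the transcript is good and $dP/dP'>e^\varepsilon$ has probability at most $e^{-\ell}\le\delta/2$ under $P$. Combined with~\eqref{EqGoodProb}, this gives $P(\mathcal S)\le e^\varepsilon P'(\mathcal S)+\delta$ for every event $\mathcal S$. The ordered pair of neighbors was arbitrary, so part (a) follows.

\paragraph{Accuracy.}
Let $\Data$ be feasible and the transcript good. By Lemma~\ref{LemProg}, the algorithm does not stop early, and $\tau^N\le2e^{-N/32}\le\rho$. A record that is active at the end has $s_i(y^N)>0$, so it is not missed. An inactive record owns weight at least $8/K$, and all records together own weight at most $896\,\db N$. Hence at most $112\,\db KN$ records are missed.

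The choices~\eqref{EqPar2} give $K=O(N\Lambda^{3/2}T^4\ell^4/\varepsilon)$. Since $T\le2(4J)^J$, both $\log T$ and $\log\Lambda$ are $O\big(\sqrt{\log(d+15)\log\log(d+15)}\big)$. This proves part (b).

\paragraph{Running time.}
The algorithm solves $N(T+1)$ convex programs in $O(d^2)$ variables. Appendix~\ref{AppComp} shows that approximate solutions, computable in polynomial time, suffice. This proves part (c).

\subsection{Proof of Lemma~\ref{LemNorm}}

We use induction on the stage. A public pair has weight one, so its vector always satisfies the claim. In the first stage we have $H\succeq2I$ and $s_i(y^0)\ge1$, so that $\|g_i\|_{H^{-1}}\le1$.

Suppose that the claim holds in stage $t$, and let $(\Delta,M)$ be the minimizer in Step~2. By~\eqref{EqStat}, we have $M\preceq4H^{-1}$, and hence $g_i^TMg_i\le4$ for every relevant $g_i$. By~\eqref{EqGood},
\[
|\widehat u_i-u_i|\le\frac1{4p}+2\kappa\le\frac1{2p}.
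\]
The function $\log f'$ is $p$-Lipschitz, so $\mu_i/2\le\widehat\mu_i\le2\mu_i$. The Hessian of the next stage therefore satisfies
\[
H_{\mathrm{next}}\succeq\tfrac14H+2\sum_i\widehat\mu_i\,g_ig_i^T\succeq M^{-1}\succeq\tfrac14H,
\]
where the sum runs over the records of $\Data$ that are active in stage $t$.

Every owned vector of the next stage has the form $g/2$, with $g$ relevant in stage $t$. It satisfies the claim because $H_{\mathrm{next}}\succeq H/4$. Finally, let a record of $\Data\cup\Data'$ stay active, and put $\widehat w_i=1+\ip{g_i}{\widetilde\Delta}$. Its new vector is $g_i/\widehat w_i$. Since $\widehat u_i<-1/2$, we have
\[
g_i^TH_{\mathrm{next}}^{-1}g_i\le g_i^TMg_i\le\tfrac1m\|Bg_i\|_2^2+\tfrac1{4p}\le2\widehat w_i-1\le\widehat w_i^{\,2},
\]
as required.

\subsection{Proof of Lemma~\ref{LemLoc}}

We repeatedly use the following property of the Huber function. If $|\zeta-c|\le\omega/2$, then for every $\zeta'$,
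\begin{equation}\label{EqHuber}
\Big[h'\Big(\frac{\zeta'-c}\omega\Big)-h'\Big(\frac{\zeta-c}\omega\Big)\Big](\zeta'-\zeta)\;\ge\;|\zeta'-\zeta|\,\min\Big\{\frac{|\zeta'-\zeta|}\omega,\frac12\Big\}.
\end{equation}
Without the assumption on $\zeta$, the left side is still nonnegative.

Fix a stage. Let $\Psi^k$ be the regularizer just before the $k$th check, and let $\Delta^k$ be the corresponding minimizing step. The index $T+1$ refers to the end of $\Settle(0)$. Put $\Delta^0=0$ and $\zeta_r^k=\ip{z_r}{\Delta^k}$. Let $D^l_{rj}$ be the left side of~\eqref{EqHuber} with $\zeta=\zeta^l_r$, $\zeta'=\zeta_r^{l+1}$, $\omega=\omega_j$, and with the center $c_{rj}$ of $\Psi^{l+1}$. The \emph{energy} of the $l$th move is
\[
E_l=\sum_rv_r\sum_{j=0}^JD^l_{rj}=\frac1\theta\ip{\nabla\Psi^{l+1}(\Delta^{l+1})-\nabla\Psi^{l+1}(\Delta^l)}{\Delta^{l+1}-\Delta^l}.
\]
Set $\bar E=2^{16}\db\,T$, so that $\omega_J=16T^2\bar E$. Let $\mathcal B_k$ be the set of pairs re-centered by the $k$th check, and let $v(\mathcal B_k)$ be their total weight. By~\eqref{EqGood} and Lemma~\ref{LemNorm}, a check at scale $j$ observes each $\zeta_r^k$ with error at most $\kappa\omega_j$. Every statement below about the $k$th check uses this fact only for the first $k$ checks.

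\paragraph{The initial energy.}
At $(\Delta,M)=(0,H^{-1}/8)$, we have $u_i\le-7/8$ for all active $i$, so the third term of~\eqref{EqF} is at most $ne^{-3p/8}\le1$. The first two terms exceed their minimum over $M$ by $\db(\log32+\frac1{32}-1)\le3\db$. The fourth term equals $16\db$. The last three terms of~\eqref{EqF} are nonnegative everywhere, and $\Psi^1(0)=0$. Comparing the minimizer with this point gives $\Psi^1(\Delta^1)\le20\db$. Since $sh'(s)\le2h(s)$, we conclude that
\[
E_0\le40\db/\theta\le\bar E .
\]

\paragraph{The energy created by a check.}
Let the $k$th check be at scale $j$, and let $r\in\mathcal B_k$. Write $c$ for the old center and $\widetilde\zeta$ for the new one. Re-centering changes the derivative of the $r$th summand at $\zeta_r^k$ by $\theta v_r\iota_r$, where
\[
\iota_r=h'\Big(\frac{\zeta_r^k-\widetilde\zeta}{\omega_j}\Big)+h'\Big(\frac{\widetilde\zeta-c}{\omega_j}\Big)-h'\Big(\frac{\zeta_r^k-c}{\omega_j}\Big).
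\]
Since $h'$ is $1$-Lipschitz and $h'(0)=0$, we have $|\iota_r|\le2\kappa$. The optimality of $\Delta^k$ and $\Delta^{k+1}$, together with the monotonicity of $\partial F$, gives
\[
\ip{\nabla\Psi^{k+1}(\Delta^{k+1})-\nabla\Psi^k(\Delta^k)}{\Delta^{k+1}-\Delta^k}\le0 .
\]
It follows that $E_k\le\sum_{r\in\mathcal B_k}2\kappa\,v_r|\zeta_r^{k+1}-\zeta_r^k|$.

For $r\in\mathcal B_k$, the point $\zeta_r^k$ is within $\kappa\omega_j$ of its new center, so~\eqref{EqHuber} applies. Treating separately the cases in which $|\zeta_r^{k+1}-\zeta_r^k|$ is below and above $\omega_j/2$, and using $\kappa\le1/8$, we obtain
\[
2\kappa|\zeta_r^{k+1}-\zeta_r^k|\le\tfrac12D^k_{rj}+2\kappa^2\omega_j .
\]
Summing over $\mathcal B_k$ and rearranging yields
\begin{equation}\label{EqCreate}
E_k\le4\kappa^2\omega_j\,v(\mathcal B_k).
\end{equation}

\paragraph{The weight re-centered by a check.}
Let $k'<k$ be the previous check at scale $j$, with $k'=0$ if there is none. The centers at scale $j$ do not change between these two checks. With these centers,
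\[
|\zeta_r^{k'}-c_{rj}|\le(\gamma_{k'}+\kappa)\omega_j\ \text{ for all }r,
\qquad
|\zeta_r^k-c_{rj}|>(\gamma_k-\kappa)\omega_j\ \text{ for }r\in\mathcal B_k .
\]
We have $\gamma_k-\gamma_{k'}\ge1/(8T)$ and $\kappa\le1/(32T)$. So for each $r\in\mathcal B_k$, there is an index $l\in[k',k)$ with
\begin{equation}\label{EqLong}
|\zeta_r^{l+1}-\zeta_r^l|\ge\frac{\omega_j}{16T^2}.
\end{equation}
Take the first such $l$. The earlier moves sum to less than $\omega_j/(16T)$, and hence $|\zeta_r^l-c_{rj}|\le\omega_j/2$. By~\eqref{EqHuber}, we get $D^l_{rj}\ge\omega_j/(256T^4)$. Summing over $\mathcal B_k$ gives $\omega_jv(\mathcal B_k)\le256T^4\sum_{l=k'}^{k-1}E_l$. We substitute this into~\eqref{EqCreate} and use $1024\kappa^2T^5\le1/\Lambda$, obtaining the contraction
\begin{equation}\label{EqContract}
E_k\le\frac1\Lambda\max_{k'\le l<k}E_l .
\end{equation}
In particular, $E_l\le\bar E$ for every $l$.

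\paragraph{The top scale.}
The centers at scale $J$ are always zero. Let $X_l=\|\Delta^{l+1}-\Delta^l\|_H$. By Lemma~\ref{LemNorm}, we have $|\zeta_r^{l+1}-\zeta_r^l|\le X_l$ for all $r$. If $\|\Delta^l\|_H\le\omega_J/2$, then~\eqref{EqHuber} applies at scale $J$ to every pair, and gives
\[
E_l\ge\sum_rv_r(\zeta_r^{l+1}-\zeta_r^l)^2\min\Big\{\frac1{\omega_J},\frac1{2X_l}\Big\}=X_l\min\Big\{\frac{X_l}{\omega_J},\frac12\Big\}.
\]
Equivalently, $X_l\le\max\{\sqrt{\omega_JE_l},\,2E_l\}$. Since $E_l\le\bar E$, this is at most $\omega_J/(4T)$. By induction, $\|\Delta^l\|_H\le l\omega_J/(4T)\le\omega_J/2$ for all $l\le T+1$. This proves the first claim of the lemma.

The same inequality shows that $E_l\le\bar E/\omega_J^3$ forces $X_l<1/(16T^2)$, which rules out~\eqref{EqLong}. Since $\omega_J^3=\Lambda^{Q-1}$, we have shown that
\begin{equation}\label{EqQuiet}
\max_{k'\le l<k}E_l\le\Lambda^{-(Q-1)}\bar E\quad\Longrightarrow\quad\mathcal B_k=\emptyset .
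\end{equation}
When $\mathcal B_k$ is empty, the objective and its minimizer do not change, and $E_k=0$.

\paragraph{The recursion.}
Define the \emph{inflow} of a call of $\Settle(j)$ to be the largest energy of a check made between the end of the previous call of $\Settle(j)$ and the start of this one. For the first call in the stage, define it to be $E_0$. We claim that for $j<J$, a call with inflow $E$ satisfies the following:
\begin{enumerate}
\item[(i)] every check in its $q$th repetition has energy at most $\Lambda^{-q}E$;
\item[(ii)] its last check re-centers no pair.
\end{enumerate}
We use downward induction on $j$, and for fixed $j$, induction over the successive calls and over $q$. When $j=J-1$, the inner calls below are empty.

Consider the first repetition. The last check of the previous call, if there is one, has energy zero by (ii). Hence the inner call of $\Settle(j+1)$ has inflow at most $E$, and its checks have energy at most $E/\Lambda$. For the ensuing $\Chk(j)$, the maximum in~\eqref{EqContract} is thus at most $E$, so its energy is at most $E/\Lambda$.

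In repetition $q>1$, the inflow of the inner call is the energy of the preceding $\Chk(j)$, which is at most $\Lambda^{-(q-1)}E$. The checks of the inner call then have energy at most $\Lambda^{-q}E$. For the ensuing $\Chk(j)$, the maximum in~\eqref{EqContract} is at most $\Lambda^{-(q-1)}E$. This proves (i). For $q=Q$, this maximum is at most $\Lambda^{-(Q-1)}\bar E$, and (ii) follows from~\eqref{EqQuiet}.

By (ii), the last check of $\Settle(j)$ leaves the minimizer unchanged. Since it re-centers no pair, it certifies that $|\ip{z_r}{\Delta}-c_{rj}|\le(\gamma_k+\kappa)\omega_j\le\omega_j/2$ for all $r$. This completes the proof.

\subsection{Proof of Lemma~\ref{LemSens}}

Use the subscript $-$ for the smaller of the two data sets and $+$ for the larger. The two objectives have the form $\mathcal G$ and $\mathcal G+\mathcal P$, where the convex function $\mathcal P$ collects all terms of~\eqref{EqF} and~\eqref{EqPsi} that belong to the extra record. By Lemma~\ref{LemNorm}, we have $0\preceq H_+-H_-\preceq VH$, and so $H/2\preceq H_-\preceq H$. Define
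\[
X=\|\Delta_+-\Delta_-\|_{H_-},\qquad\Phi=\|M_+^{-1/2}(M_+-M_-)M_-^{-1/2}\|_F .
\]
Every relevant $g$ has $\|g\|_{H_-^{-1}}^2\le2$, and~\eqref{EqStat} gives $M_\pm\preceq4H_-^{-1}$. Hence
\begin{equation}\label{EqMoves}
|\ip{g}{\Delta_+-\Delta_-}|\le\sqrt2X,\qquad|g^T(M_+-M_-)g|\le\Phi\,\|g\|_{M_+}\|g\|_{M_-}\le8\Phi .
\end{equation}

By optimality, $0$ is a subgradient of $\mathcal G$ at $(\Delta_-,M_-)$. Likewise, $-\pi$ is a subgradient of $\mathcal G$ at $(\Delta_+,M_+)$, for some subgradient $\pi$ of $\mathcal P$. We bound in two ways the inner product of $-\pi$ with the difference of the two minimizers.

For a lower bound, note that each convex summand of $\mathcal G$ makes a nonnegative contribution. The term $-\log\det M$ contributes $\tr[(M_-^{-1}-M_+^{-1})(M_+-M_-)]=\Phi^2$. Scale $j$ is localized at one of the two minimizers. By~\eqref{EqHuber} and~\eqref{EqMoves}, the Huber terms at this scale contribute at least $\theta X\min\{X/\omega_j,1/3\}$.

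For an upper bound, recall that $0\le f'\le1$, that $1/K=V/16$, and that the extra record owns weight at most $V$. By~\eqref{EqMoves}, the inner product is at most
\[
\frac V{16}\big(8\Phi+2\sqrt2X\big)+\frac V4\cdot8\Phi+V\cdot\frac{3\lambda}2\cdot\sqrt2X\le V(3\Phi+X).
\]
Combining the two bounds gives
\begin{equation}\label{EqSensBasic}
\Phi^2+\theta X\min\{X/\omega_j,\,1/3\}\le3V\Phi+VX .
\end{equation}
Note that $3V\Phi-\Phi^2\le3V^2$. If $X>\omega_j/3$, then~\eqref{EqSensBasic} and $V\le\theta/10$ give $X\le13V^2/\theta<1/3$, a contradiction. Therefore $\theta X^2/\omega_j\le3V^2+VX$, which implies $X\le3V\omega_j/\theta$. The first claim follows because $\|\cdot\|_H\le\sqrt2\|\cdot\|_{H_-}$.

When $j=0$, inequality~\eqref{EqSensBasic} gives $\Phi^2\le3V\Phi+3V^2/\theta$, and hence $\Phi\le5V/\theta\le1/2$. Let $\sigma_k$ be the eigenvalues of $M^{-1/2}M'M^{-1/2}$. Then $\Phi^2=\sum_k(\sigma_k-1)^2/\sigma_k$, so every $\sigma_k$ is at most $2$. It follows that $\sum_k(\sigma_k-1)^2\le2\Phi^2$, which is the second claim.

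\subsection{Proof of Lemma~\ref{LemProg}}

Let $y^*=(x^*,0)$, so that $s_i(y^*)\ge0$ for every record. Let $\Mass_t=\|y^*-y^t\|_{\List}$, computed with the list of stage $t$ after Step~1. We prove the lemma by induction on $t$, together with the bound
\begin{equation}\label{EqMass}
\Mass_t\le5000\,\db .
\end{equation}
It holds at $t=0$, since $\Mass_0\le\sqrt2(\sqrt d+2)+1$.

\paragraph{A basic inequality.}
Let $(\Delta,M)$ be the minimizer in Step~2. For each active record, put $q_i=g_i^TMg_i\le4$ and $w_i^*=s_i(y^*)/s_i(y^t)\ge0$. Multiplying~\eqref{EqStat} by $M$ and taking traces gives $\sum_i\mu_iq_i\le\db$.

Replacing each $f(u_i)$ by its tangent at the minimizer preserves the optimality conditions. Hence $\Delta$ minimizes
\[
-2\sum_i\mu_i\ip{g_i}{\cdot}+256\,\db\,\big|\ip{g_0}{\cdot}+\tfrac1{16}\big|+\lambda\|\cdot\|_{\List}+\Psi(\cdot).
\]
We compare it with $\Delta^*=(y^*-y^t)/16$. This step satisfies $\ip{g_0}{\Delta^*}=-1/16$ and $\ip{g_i}{\Delta^*}=(w_i^*-1)/16$. Using $-2\ip{g_i}{\Delta}=u_i+1-q_i$ and~\eqref{EqLip}, we find that
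\begin{equation}\label{EqRaw}
\sum_i\mu_i\big(\tfrac78+u_i\big)+\tfrac18\sum_i\mu_iw_i^*+256\,\db\,\big|\ip{g_0}{\Delta}+\tfrac1{16}\big|+\tfrac\lambda2\|\Delta\|_{\List}\le\tfrac{3\lambda}{32}\Mass_t+\db .
\end{equation}
If $u_i\ge-3/4$, then $\frac78+u_i\ge(1+|u_i|)/14$. If $u_i<-3/4$, then
\[
\mu_i\Big[\frac{1+|u_i|}{14}-\frac78-u_i\Big]\le2|u_i|\,e^{p(u_i+1/2)}\le\tfrac32e^{-p/4}\le\frac1n .
\]
Substituting these bounds and~\eqref{EqMass} into~\eqref{EqRaw} yields
\begin{equation}\label{EqBasic}
\tfrac1{14}\sum_i\mu_i(1+|u_i|)+\tfrac18\sum_i\mu_iw_i^*+256\,\db\,\big|\ip{g_0}{\Delta}+\tfrac1{16}\big|+\tfrac\lambda2\|\Delta\|_{\List}\le4\db .
\end{equation}
Every term on the left is nonnegative.

\paragraph{The two claims.}
The third term of~\eqref{EqBasic} gives $|\ip{g_0}{\Delta}+\frac1{16}|\le\frac1{64}$. The noise changes $\ip{g_0}{\Delta}$ by at most $\kappa\le\frac1{64}$. Since $\tau^{t+1}/\tau^t=1+\ip{g_0}{\widetilde\Delta}$, this ratio lies in $[29/32,31/32]$. The first term of~\eqref{EqBasic} gives $\sum_i\mu_i\le56\db$. By Lemma~\ref{LemNorm}, the appended weight is $8\sum_i\widehat\mu_i\le896\db$.

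\paragraph{The next value of $\Mass$.}
Let $\widehat w_i=1+\ip{g_i}{\widetilde\Delta}$. The next list consists of the halved old pairs, the pairs appended in Step~4, and one new public pair, which contributes exactly $1$. Therefore
\begin{equation}\label{EqNext}
\Mass_{t+1}\le\tfrac12\big(\Mass_t+\|\Delta\|_{\List}+\|\widetilde\Delta-\Delta\|_{\List}\big)+4\sum_i\widehat\mu_i|w_i^*-\widehat w_i|+1 .
\end{equation}
By~\eqref{EqBasic}, we have $\frac12\|\Delta\|_{\List}\le4\db/\lambda=1024\db$.

By the induction hypothesis, the total weight of the current list is at most $900\,\db N$. Also $\sum_rv_r\|z_r\|_{H^{-1}}^2=\db$. Hence~\eqref{EqGood} and the Cauchy--Schwarz inequality give
\[
\|\widetilde\Delta-\Delta\|_{\List}\le\kappa\sum_rv_r\|z_r\|_{H^{-1}}\le30\kappa\,\db\sqrt N\le\db .
\]
Finally, $1+\ip{g_i}{\Delta}=(q_i+1-u_i)/2$, so that $|\widehat w_i|\le3(1+|u_i|)$. By Lemma~\ref{LemNorm} and~\eqref{EqBasic},
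\[
4\sum_i\widehat\mu_i|w_i^*-\widehat w_i|\le8\sum_i\mu_iw_i^*+24\sum_i\mu_i(1+|u_i|)\le336\cdot4\db=1344\,\db .
\]
Inserting these bounds into~\eqref{EqNext} gives $\Mass_{t+1}\le(2500+1024+1+1344)\db+1\le5000\db$. This completes the induction.

\section{Discussion}

We have shown that efficient private linear programming, with polylogarithmic dependence on the accuracy, requires giving up only $d^{1+o(1)}/\varepsilon$ constraints. The Hessian of the barrier stays secret throughout. What is published of it is a sketch just large enough for each record to compute its own weight.

Several questions remain. The factor $\chi(d)$ comes from the recursion in Algorithm~\ref{AlgLoc}, and we do not know whether it can be made polylogarithmic. Our dependence on $\log(1/\rho)$ is quadratic, whereas that of the exponential mechanism is linear. This matters for programs with no margin that must be satisfied exactly, where the required value of $\log(1/\rho)$ can itself be of order $d$. We claim nothing for that problem, which is studied in~\cite{KMMST,ENNV}. Finally, our analysis uses $\delta>0$ in an essential way, and it would be interesting to know what can be achieved in polynomial time under pure privacy.

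\appendix

\section{Proof of Lemma~\ref{LemGauss}}\label{AppGauss}

After an affine change of variables, we may assume that $\Sigma=I$ and $\Sigma'=I+G$, where $G$ has eigenvalues $\sigma_k$ with $\sum_k\sigma_k^2\le\beta^2$. Evaluating the Gaussian integral gives
\[
D_\alpha=\frac\alpha2(w-w')^T(I+\alpha G)^{-1}(w-w')+\frac1{2(\alpha-1)}\sum_k\big[\alpha\log(1+\sigma_k)-\log(1+\alpha\sigma_k)\big].
\]
Since $\alpha|\sigma_k|\le1/2$, the first term is at most $\alpha\beta^2$, and the $k$th bracket is at most $\alpha^2\sigma_k^2$. As $\alpha\ge2$, the second term is also at most $\alpha\beta^2$.

\section{Approximate minimization}\label{AppComp}

Consider a good prefix, and either of the two data sets $\Data$ and $\Data'$. By Lemma~\ref{LemLoc}, and by Lemma~\ref{LemSens} with $j=J$, both minimizing steps have $H$-norm at most $3\omega_J/4$. Near either of them, the Huber terms at scale $J$ are therefore exactly quadratic, and they supply curvature at least $\theta H/(2\omega_J)$.

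The excess of $F+\Psi$ over its minimum is at least the sum of the Bregman divergences of these terms and of $-\log\det M$. It follows that there is a tolerance, inverse polynomial in $K$, $\omega_J$ and $1/\theta$, such that every point $(\Delta_c,M_c)$ with smaller excess satisfies
\begin{equation}\label{EqApprox}
\|\Delta_c-\Delta\|_H\le V,\qquad\|M^{-1/2}M_cM^{-1/2}-I\|_F\le V,
\end{equation}
where $(\Delta,M)$ is the exact minimizer for the same data set.

By~\eqref{EqStat} and Lemma~\ref{LemNorm}, the matrix $M$ lies between $H^{-1}/(2n+1)$ and $8H^{-1}$. Change coordinates so that the Hessian of the data set at hand is the identity. The minimizer then lies in a known convex region of polynomial size, on which the objective is polynomially bounded. The ellipsoid method~\cite{GLS} reaches the required tolerance in time polynomial in $n$, $d$, $N$ and $\log K$. We always stop it after this much time, so the running time is bounded on bad transcripts as well.

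Suppose that the releases use $(\Delta_c,M_c)$, while the analysis continues to refer to the exact minimizers. We proved~\eqref{EqGoodProb} with half the tolerances in~\eqref{EqGood}. Since $V\le\kappa/2$ and $V\le1/(64p)$, the errors~\eqref{EqApprox} fit within the other half. Lemmas~\ref{LemNorm}--\ref{LemProg} use the releases only through~\eqref{EqGood}, so they are unaffected. In the privacy argument, the standardized difference of the means grows from at most $\beta/2$ to at most $\beta/2+3V/\nu\le\beta$. The standardized difference of the covariances of a row of $B$ is at most $20V/\theta\le\beta$. Parts (a) and (b) of Theorem~\ref{ThmMain} therefore continue to hold.

\section{Proof of Proposition~\ref{PropLower}}\label{AppLower}

Let $k_0=\lfloor1/\varepsilon\rfloor$. For $\sigma\in\{-1,1\}^d$, take $k_0$ copies of the record $(\sigma_je_j,\,d^{-1/2})$ for each $j$. This data set is feasible, with $x^*=\sigma/\sqrt d$. The records of group $j$ are all missed unless $\sigma_jx_j>0$.

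Fix the other signs, and let $p_\pm$ be the probability that $\sigma_jx_j\le0$ when $\sigma_j=\pm1$. Changing $\sigma_j$ takes $2k_0$ additions and removals. Group privacy gives $1-p_+\le e^2p_-+2k_0e^2\delta$, and hence $p_++p_-\ge1/10$. For uniformly random $\sigma$, the expected number of missed records is therefore at least $dk_0/20$. By assumption, it is at most $k+dk_0/100$. Thus $k\ge dk_0/25\ge d/(50\varepsilon)$.

\begin{thebibliography}{99}
\small

\bibitem{AKTVZ} D.~Alabi, P.~K. Kothari, P.~Tankala, P.~Venkat and F.~Zhang. Privately estimating a Gaussian: efficient, robust, and optimal. In \emph{STOC}, 2023.

\bibitem{AG} S.~Apers and S.~Gribling. Quantum speedups for linear programming via interior point methods. arXiv:2311.03215.

\bibitem{BST} R.~Bassily, A.~Smith and A.~Thakurta. Private empirical risk minimization: efficient algorithms and tight error bounds. In \emph{FOCS}, 2014.

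\bibitem{BMNS} A.~Beimel, S.~Moran, K.~Nissim and U.~Stemmer. Private center points and learning of halfspaces. In \emph{COLT}, 2019.

\bibitem{BBDS} J.~Blocki, A.~Blum, A.~Datta and O.~Sheffet. The Johnson--Lindenstrauss transform itself preserves differential privacy. In \emph{FOCS}, 2012.

\bibitem{BBL} S.~Boucheron, O.~Bousquet and G.~Lugosi. Theory of classification: a survey of some recent advances. \emph{ESAIM: Probability and Statistics}, 9, 2005.

\bibitem{Brown24} G.~Brown, J.~Hayase, S.~Hopkins, W.~Kong, X.~Liu, S.~Oh, J.~C. Perdomo and A.~Smith. Insufficient statistics perturbation: stable estimators for private least squares. In \emph{COLT}, 2024.

\bibitem{BHS} G.~Brown, S.~Hopkins and A.~Smith. Fast, sample-efficient, affine-invariant private mean and covariance estimation for subgaussian distributions. In \emph{COLT}, 2023.

\bibitem{CMS} K.~Chaudhuri, C.~Monteleoni and A.~D. Sarwate. Differentially private empirical risk minimization. \emph{Journal of Machine Learning Research}, 12, 2011.

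\bibitem{CLS} M.~B. Cohen, Y.~T. Lee and Z.~Song. Solving linear programs in the current matrix multiplication time. In \emph{STOC}, 2019.

\bibitem{DMNS} C.~Dwork, F.~McSherry, K.~Nissim and A.~Smith. Calibrating noise to sensitivity in private data analysis. In \emph{TCC}, 2006.

\bibitem{ENNV} A.~Ene, H.~L. Nguyen, T.~D. Nguyen and A.~Vladu. Solving linear programs with differential privacy. In \emph{APPROX/RANDOM}, 2025.

\bibitem{FKT} V.~Feldman, T.~Koren and K.~Talwar. Private stochastic convex optimization: optimal rates in linear time. In \emph{STOC}, 2020.

\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{HRRU} J.~Hsu, A.~Roth, T.~Roughgarden and J.~Ullman. Privately solving linear programs. In \emph{ICALP}, 2014.

\bibitem{KMS} G.~Kamath, A.~Mouzakis and V.~Singhal. New lower bounds for private estimation and a generalized fingerprinting lemma. In \emph{NeurIPS}, 2022.

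\bibitem{KMMST} H.~Kaplan, Y.~Mansour, S.~Moran, U.~Stemmer and N.~Tur. On differentially private linear algebra. In \emph{STOC}, 2025.

\bibitem{KMST20} H.~Kaplan, Y.~Mansour, U.~Stemmer and E.~Tsfadia. Private learning of halfspaces: simplifying the construction and reducing the sample complexity. In \emph{NeurIPS}, 2020.

\bibitem{KLNRS} S.~P. Kasiviswanathan, H.~K. Lee, K.~Nissim, S.~Raskhodnikova and A.~Smith. What can we learn privately? \emph{SIAM Journal on Computing}, 40(3), 2011.

\bibitem{KDH} R.~Kuditipudi, J.~Duchi and S.~Haque. A pretty fast algorithm for adaptive private mean estimation. In \emph{COLT}, 2023.

\bibitem{LS} Y.~T. Lee and A.~Sidford. Solving linear programs with $\widetilde O(\sqrt{\mathrm{rank}})$ linear system solves. arXiv:1910.08033.

\bibitem{LSZZZ} S.~C. Liu, Z.~Song, H.~Zhang, L.~Zhang and T.~Zhou. Space-efficient interior point method, with applications to linear programming and maximum weight bipartite matching. arXiv:2009.06106.

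\bibitem{MT} F.~McSherry and K.~Talwar. Mechanism design via differential privacy. In \emph{FOCS}, 2007.

\bibitem{Mironov} I.~Mironov. R\'enyi differential privacy. In \emph{CSF}, 2017.

\bibitem{NUZ} H.~L. Nguyen, J.~Ullman and L.~Zakynthinou. Efficient private algorithms for learning large-margin halfspaces. In \emph{ALT}, 2020.

\bibitem{PW} M.~Pilanci and M.~J. Wainwright. Newton Sketch: a linear-time optimization algorithm with linear-quadratic convergence. arXiv:1505.02250.

\bibitem{SS} D.~A. Spielman and N.~Srivastava. Graph sparsification by effective resistances. \emph{SIAM Journal on Computing}, 40(6), 2011.

\bibitem{TKE} S.~P. Tarasov, L.~G. Khachiyan and I.~I. Erlikh. The method of inscribed ellipsoids. \emph{Soviet Mathematics Doklady}, 37, 1988.

\end{thebibliography}

\end{document}
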